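\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}\newcommand{\bS}{\mathbb{S}}\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\Db}{\mathrm{D}^{b}}\newcommand{\QS}{\mathrm{QS}}
\newcommand{\Hom}{\operatorname{Hom}^{\bullet}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
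\title{Residual categories of Fano varieties with finitely many torus-invariant curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $X$ be a smooth complex Fano variety on which a torus acts with finitely many fixed points and finitely many invariant curves. We decompose the derived category of $X$ according to the spectrum of its small quantum cohomology. This proves for $X$ the conjecture of Kuznetsov and Smirnov on Lefschetz collections and residual categories, with invariance under the identity component of the automorphism group.
\end{abstract}
\maketitle

\section{Introduction}

The derived category of a Fano variety is expected to reflect the structure of its quantum cohomology. The first statement of this kind is Dubrovin's conjecture~\cite{Du}, which relates full exceptional collections to semisimplicity of the big quantum cohomology. Kuznetsov and Smirnov proposed that the small quantum cohomology carries finer information: it should describe how such a collection behaves under twists by line bundles.

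Let $X$ be a smooth complex Fano variety of index $m$, so that $\omega_X\cong\cO(-m)$. Its \emph{quantum spectrum} $\QS_X$ is the spectrum of the small quantum cohomology ring, with all quantum parameters equal to $1$. The class $c_1(X)$ is a function $\kappa$ on this finite scheme. The grading gives an action of $\mu_m$ on $\QS_X$, and we denote by $g$ the generator that multiplies $\kappa$ by $e^{2\pi i/m}$.

\begin{conjecture}[{\cite{KS2}, extending \cite{KS1}}]\label{conj}
If the big quantum cohomology of $X$ is generically semisimple, there is an $\operatorname{Aut}(X)$-invariant semiorthogonal decomposition
\begin{equation}\label{eq:main}
\Db(X)=\langle\cR,\cA,\cA(1),\dots,\cA(m-1)\rangle
\end{equation}
with the following properties.
\begin{enumerate}
\item $\cA$ is generated by $k$ exceptional objects, where $mk$ is the length of $\{\kappa\ne0\}\subset\QS_X$.
\item The \emph{residual category} $\cR$ is a completely orthogonal sum of subcategories $\cR_x$, indexed by the points $x\in\QS_X$ with $\kappa(x)=0$. Each $\cR_x$ has a full exceptional collection whose length is the length of $\QS_X$ at $x$.
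\item The functor $\mathbb L_{\cA}(-\otimes\cO(1))$, where $\mathbb L$ is the left mutation, takes $\cR_x$ to $\cR_{gx}$.
\end{enumerate}
\end{conjecture}

The evidence for the conjecture comes from explicit collections, notably on:
\begin{itemize}
\item some Grassmannians of type $A$, see \cite{Fo,KS1};
\item adjoint and coadjoint Grassmannians of classical types, see \cite{KS2};
\item the Cayley plane and two Grassmannians of type $F_4$, see \cite{BKS,Sm};
\item some horospherical varieties of Picard rank one, see \cite{GPPS,Ca}.
\end{itemize}
Full exceptional collections, with no Lefschetz structure specified, are known on projective toric varieties~\cite{Ka} and on all flag varieties~\cite{SvdK}. For toric Fano varieties, Wuebben~\cite{Wu} shows by mirror symmetry that objects over a common critical value are orthogonal.

We call a smooth projective variety a \emph{GKM variety} if a torus acts on it with finitely many fixed points and finitely many invariant curves. Flag varieties and toric varieties are GKM. So are horospherical varieties and equivariant compactifications of reductive groups, when they are smooth and projective. We prove the following.

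\begin{theorem}\label{thm:main}
Every Fano GKM variety has a decomposition \eqref{eq:main} with properties \textup{(1)}, \textup{(2)} and \textup{(3)}.
\end{theorem}

No semisimplicity assumption is needed. Exceptional objects are rigid, so all components are invariant under the identity component of $\operatorname{Aut}(X)$. We do not prove invariance under the other components of this group.

The proof works with the equivariant derived category of a two-dimensional torus. Equivariant quantum cohomology attaches to each element $\lambda$ of its Lie algebra a periodic configuration of points in~$\CC$. For large $\lambda$ the Bia\l ynicki-Birula decomposition provides an infinite exceptional collection indexed by these points. We move it towards $\lambda=0$ by mutations. The difficulty is to show that the result does not depend on the path. A failure would occur along a complex curve in the Lie algebra, and by the maximum principle this curve would reach the region of large $\lambda$, where the collection is explicit. Once the collection is known to be single-valued, the Lefschetz structure and the orthogonality follow from monodromy.

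Section~\ref{s:prel} contains the categorical preliminaries. The configuration is constructed in Section~\ref{s:cover}, and the collections for large $\lambda$ in Section~\ref{s:infinity}. Section~\ref{s:ext} extends them inwards. We prove Theorem~\ref{thm:main} in Section~\ref{s:proof} and give some applications in Section~\ref{s:app}.

\section{Preliminaries}\label{s:prel}

Theorem~\ref{thm:main} is clear for $\PP^1$, so let $\dim X\ge2$. The GKM condition means that the tangent weights at each fixed point are pairwise linearly independent. This persists for a general two-dimensional subtorus $T$. After composing the action with the $m$-th power map, we can linearize $\cO(1)$ so that $\cO(m)\cong\omega_X^{-1}$ equivariantly.

We write $M$ for the character lattice of $T$, $\ft=\ft_\RR\otimes\CC$ for its Lie algebra, and $n$ for the number of fixed points. We fix a Euclidean norm on $\ft_\RR$. A complex line in $\ft$, and each of its points, is \textbf{real} if it is spanned by a vector of $\ft_\RR$. A real line is either \textbf{rational} or \textbf{irrational}.

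Put $\cC=\mathrm D^b_T(X)$. For $E,F\in\cC$ the space $\Hom(E,F(\mu))$ vanishes for all but finitely many $\mu\in M$. Members of exceptional collections are considered up to shift.

\subsection{Transport}

Let $z\colon J\to\CC$ be a finite configuration whose \textbf{heights} $h(a)=\Im z(a)$ are distinct. A collection over $z$ is a family $(E_a)_{a\in J}$ that is exceptional in the order of increasing height. Let the points move without colliding. When two heights cross, we keep the object of the right point and mutate the object of the left point through it. By the braid relations~\cite{Bo}, this \textbf{transport} depends only on the homotopy class of the motion. The same rule applies to semiorthogonal decompositions with admissible components.

\begin{lemma}\label{l:transport}
\begin{enumerate}
\item The object $E_a$ is unchanged as long as no point crosses the ray $z(a)+\RR_{>0}$.
\item A product of braids supported in disjoint discs fixes a collection if and only if each factor does.
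\item A semiorthogonal decomposition fixed by the full twist is completely orthogonal.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the definition. For (2), move the discs to disjoint ranges of heights; each factor then acts on its own subcollection. For (3), recall that the full twist acts by the Serre functor or its inverse~\cite{Bo}, and apply Serre duality.
\end{proof}

\subsection{Bases}

Let $P$ be a free $M$-set with finitely many orbits, which we call \textbf{strands}. Let $h\colon P\to\RR$ satisfy $h(a+\mu)=h(a)+2\pi\mu(\xi)$ for some nonzero $\xi\in\ft_\RR$. Choose an order of the strands. Write $a\prec b$ if $h(a)<h(b)$, or if $h(a)=h(b)$ and the strand of $a$ comes strictly first.

\begin{definition}
A \textbf{basis} of a triangulated category with an action of $M$ is a generating family of exceptional objects $(E_a)_{a\in P}$ such that $E_{a+\mu}=E_a(\mu)$, and $\Hom(E_a,E_b)=0$ for $a\ne b$ unless $a\prec b$.
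\end{definition}

A \textbf{chain} is a sequence $a_0\prec a_1\prec\dots$ with all $\Hom(E_{a_i},E_{a_{i+1}})\ne0$. In a subcategory of $\cC$ there are finitely many possible steps modulo $M$. Hence only finitely many chains begin or end at a given element and stay in a bounded range of heights.

The next lemma is an abstract form of the window construction of \cite{HL,BFK}.

\begin{lemma}\label{l:lift}
Let $0=\cC_0\subset\dots\subset\cC_r=\cC$ be $M$-invariant thick subcategories. Suppose each $\cC_k/\cC_{k-1}$ has a basis indexed by $P_k$, all with the same $\xi$, and extend the orders of the strands to $\bigsqcup P_k$. Then these bases lift uniquely to a basis of $\cC$ with $E_a\in\cC_k$ for $a\in P_k$. If $a\not\prec b$, then $\Hom(E_a,E_b)$ is unchanged in the quotient by any $\cC_k$ containing neither object.
\end{lemma}
\begin{proof}
Suppose that $\cC_{k-1}$ has its basis, and let $G$ be any lift of the object indexed by $a\in P_k$. Take a maximal $c\succ a$ with $\Hom(E_c,G)\ne0$, and mutate $G$ to the left through $E_c$. This creates new morphisms only from objects joined to $E_c$ by a chain. So after finitely many steps $\Hom(E_c,G)=0$ for all $c\succ a$. In the same way, right mutations achieve $\Hom(G,E_c)=0$ for all $c\prec a$, and they preserve the first vanishing. This defines $E_a$.

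Let $a\not\prec b$. Dividing by the objects $E_c$ with $c\succ a$ changes no morphisms into $E_b$, or into the $E_{c'}$ with $c'\prec a$. Dividing next by these $E_{c'}$ changes no morphisms out of $E_a$. This proves the last assertion, which implies that the lifts form a basis. Applied to two lifts of the same object, the argument gives uniqueness.
\end{proof}

Unless stated otherwise, strands from smaller steps of the filtration come later in the order.

\subsection{Frames}

In Section~\ref{s:cover} we construct a branched covering of a ball in $\ft$ with a free action of $M$. Its general fibre $P_\lambda$ has $n$ strands. It carries a holomorphic function $u$ with
\[
u(a+\mu)=u(a)+2\pi i\,\mu(\lambda).
\]
For a parameter $t=(\lambda,\varphi)\in\ft\times\RR$ put
\[
z(a)=e^{-i\varphi}u(a),\qquad h(a)=\Im z(a),\qquad \xi=\Re(e^{-i\varphi}\lambda).
\]
We call $t$ \textbf{generic} if the fibre is unramified and $h$ is injective on it. A \textbf{frame} at a generic $t$ is a basis of $\cC$ with these heights. Points of special fibres are counted with multiplicity.

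\begin{definition}
A \textbf{local model} at $t_0$ consists of the following $M$-equivariant data:
\begin{itemize}
\item a partition of the fibre into finite \textbf{clusters}, with $h$ constant on each cluster;
\item subcategories $\cC_C$, one for each cluster, which generate $\cC$ and satisfy $\Hom(\cC_C,\cC_{C'})=0$ for $C\ne C'$ unless $h(C)<h(C')$;
\item at one nearby generic parameter, a full collection in each $\cC_C$ over the points coming from $C$.
\end{itemize}
\end{definition}

The inequalities $h(C)<h(C')$ that occur are finite in number modulo $M$, so they persist near~$t_0$. Transport inside the clusters therefore gives frames at all nearby generic parameters. These may be multivalued, with monodromy around the collisions inside clusters. A family of frames is \textbf{flat} if near every parameter it is given by a single-valued local model. A flat family obeys the mutation rule, so on a connected open set it is determined by any one of its members.

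\begin{lemma}\label{l:glue}
In Lemma~\textup{\ref{l:lift}}, suppose the quotients have families of bases near $t_0$, given by single-valued local models whose clusters we call blocks. Let $(E_a)$ be a lifted basis for the heights at $t_0$. Assume that:
\begin{enumerate}
\item[(a)] if $a,b$ are in different blocks, $h(a)=h(b)$ and $\Hom(E_a,E_b)\ne0$, then the block of $a$ lies strictly to the left of the block of $b$;
\item[(b)] merging the blocks of all such pairs produces finite sets.
\end{enumerate}
Then the lifted frames form a flat family near $t_0$.
\end{lemma}
\begin{proof}
Take the sets in (b) as clusters. In each cluster, shift the blocks horizontally far apart, from left to right in the order of the basis, and transport the collection to the heights at $t$. The result lifts the given bases, so by uniqueness it is the lifted frame at $t$. In particular it is single-valued.

It remains to compare this transport with the one for the true positions. They can differ only when the heights of $a\in B$ and $b\in B'$ cross, where $B$ precedes $B'$ but does not lie to its left. By~(a), no sequence of nonzero morphisms between blocks leads from $B$ to $B'$. Modulo the blocks after $B'$, the current object $E_b$ lies in the span of $B'$, and $E_a$ lies in the span of the blocks reachable from $B$. These spans are orthogonal. By Lemma~\ref{l:lift} so are $E_a$ and $E_b$, and neither transport changes them.
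\end{proof}

Condition (b) is automatic if $\xi$ is irrational, or if no two points of different strands have the same height.

\subsection{Stabilizers}

If $\lambda$ is not real, the set $u(P_\lambda)\subset\CC$ is discrete. In this case we only record which compactly supported braids of this set fix a frame.

\begin{lemma}\label{l:stab}
Let a braid $\beta$ be supported in a rectangle in the $z$-plane. Whether $\beta$ fixes $(E_a)_{a\in J}$ is independent of the finite set $J$, provided $J$ contains the points of the rectangle and all chains between them.
\end{lemma}
\begin{proof}
Let $J_0$ be the set of points in the rectangle. Let $J'$ consist of the points of $J$ to its right, in the same range of heights. Move $J'$ above the rectangle, and move the points on its left out of the way. We see that $\beta$ fixes the collection if and only if it fixes the image of $(E_a)_{a\in J_0}$ in $\langle J_0,J'\rangle/\langle J'\rangle$. Morphisms in this dg quotient are computed by a bar complex, whose terms are indexed by chains between points of $J_0$.
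\end{proof}

The braids that fix the frame in this sense form its \textbf{stabilizer} $\Gamma$, which we regard as a group of braids of $u(P_\lambda)$. By Lemma~\ref{l:transport}(2), a product of braids supported in disjoint discs lies in $\Gamma$ only if each factor does. Along a local model, $\Gamma$ is carried to itself by the isotopy of the configuration. Indeed, for a given braid one finite union of clusters serves as $J$ for all nearby parameters.

Consider a family of groups $\Gamma_\lambda$, obtained from a stabilizer by isotopy and defined away from the collisions on an open set of non-real $\lambda$. We call it \textbf{flat} if it is invariant under isotopy and has the following property. For every $\lambda_0$ and every small disc around a point of $u(P_{\lambda_0})$, the braids traced in this disc by small loops near $\lambda_0$ belong to $\Gamma$. This property makes $\Gamma$ single-valued near $\lambda_0$.

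In a local model, points of different clusters that lie in one small disc carry orthogonal objects. So such a braid belongs to $\Gamma$ if and only if its restriction to each cluster fixes the collection of that cluster. With Lemma~\ref{l:transport}(2) this gives the following.

\begin{corollary}\label{c:stab}
A branch of a local model is single-valued near a non-real parameter if and only if its stabilizers form a flat family there.
\end{corollary}

\section{The spectral cover}\label{s:cover}

Let $W_p$ be the set of tangent weights at a fixed point $p$, and let $\eta_p$ be their sum. An invariant curve $e$, called an \textbf{edge}, is a $\PP^1$ with weight $w$ at one end $p$ and weight $-w$ at the other end $q$. The remaining weights at $p$ and $q$ agree modulo $w$, and $\eta_p-\eta_q=d_ew$ with $d_e=-K_X\cdot e\ge1$. The complex lines $w(\lambda)=0$ are the \textbf{walls}. The fixed components of a one-dimensional subtorus are points and edges.

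We regard weights as functions of $\lambda$. Put $f(x)=x-x\log x$ and
\[
u_p^{0}=\eta_p\log Q+\sum_{w'\in W_p}f(w').
\]
For an edge as above put $A_p=u_p^0-f(w)$ and $A_q=u_q^0-f(-w)$, with branches that agree on its wall. Then $\ell_e^0=(A_p-A_q)/w=d_e\log Q+O(1)$ is holomorphic near the wall. Given two more functions $\alpha_e,\beta_e$, we put
\begin{equation}\label{eq:potential}
\ell=\ell_e^0+\beta_e,\qquad F_e(y)=A_p+\alpha_e+e^y+e^{\ell-y}-wy .
\end{equation}
For $4|e^\ell|<|w|^2$ the critical values of $F_e$ are, modulo $2\pi i\ZZ w$, equal to $u_p^0+U_p$ and $u_q^0+U_q$, where
\begin{equation}\label{eq:normal}
U_p=\alpha_e+\Theta(w,e^\ell),\qquad U_q=\alpha_e-w\beta_e-\Theta(w,e^\ell),
\end{equation}
and $\Theta(w,K)=K/w+\dots$ is $w$ times a convergent series in $K/w^2$.

Fix a homogeneous basis $H_1,\dots,H_n$ of $H_T^*(X)$ over $\CC[\ft]$, and let $\bS=\{1/2<|\lambda|<2\}$. Degrees are complex degrees.

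\begin{proposition}\label{p:normal}
Let $\delta_0>0$ be small. For small $Q\in\CC$ and $s\in\CC^n$ there are holomorphic functions of $(\lambda,Q,s)$, all of size $O(|Q|+|s|)$:
\begin{itemize}
\item $U_p$, for $\lambda\in\bS$ at distance more than $\delta_0|\lambda|$ from the walls of $W_p$;
\item $\alpha_e$ and $\beta_e$, for $\lambda\in\bS$ at distance less than $2\delta_0|\lambda|$ from the wall of $e$.
\end{itemize}
They satisfy \eqref{eq:normal} and have the following properties.
\begin{enumerate}
\item $U_p$ depends on $Q$ through $Q^m$ and equals $\sum s_iH_i|_p$ at $Q=0$. It is homogeneous of degree $1$ if $\deg\lambda=\deg Q=1$ and $\deg s_i=1-\deg H_i$.
\item Put $u_p=u_p^0+U_p$. At $s=0$ the functions $\partial u_p/\partial s_i$ are the eigenvalues of the elements of a basis of the small equivariant quantum cohomology, and the functions $Q\partial_Qu_p$ are the eigenvalues of $c_1^T(X)$.
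\end{enumerate}
\end{proposition}
\begin{proof}
We first construct formal series. Weight a curve class $d$ by $Q^{c_1\cdot d}$. Let $J(\chi,\hbar)$ be the equivariant $J$-function at a point $\chi\in H_T^*(X)[[Q,s]]$ without constant term. We use three results.
\begin{itemize}
\item Expanded at $\hbar=0$, the restriction $J|_p$ is $e^{U_p/\hbar}$ times an invertible power series in $\hbar$. Here $U_p=\chi|_p+O(Q)$ has rational coefficients in $\lambda$, with poles on rational lines. The $U_p$ are canonical coordinates: their derivatives in $\chi$ are the eigenvalues of quantum multiplication~\cite{Gi1,Gi2}.
\item The restriction of $J$ to a fixed component $Z$ of a subtorus lies on the Givental cone of $Z$ twisted by the inverse Euler class of the normal bundle~\cite[Theorem~3.5]{FL}. The localization argument given there is equivariant for all of $T$.
\item The twisted cone is taken to the untwisted one by multiplication by $\exp(\sum f(\varrho)/\hbar)$ and by an invertible power series in $\hbar$, where $\varrho$ runs over the Chern roots of the normal bundle~\cite{CG}.
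\end{itemize}
In the last two statements the coefficients are regular along the Lie algebra of the subtorus. Taking $Z=p$, we see that $U_p$ has poles only on the walls of $W_p$.

Now take $Z=e$. By the string and divisor equations, the exponential factor replaces $Q^{d_e}$ by~$e^{\ell^0_e}$. Hence, up to an invertible power series, $J|_e$ is a combination of the $J$-function of $\PP^1$ at some point $(\alpha_e,\beta_e)$ and of its derivative $\hbar\partial_{\beta_e}$, with coefficients that are power series in $\hbar$. The restriction of this $J$-function to $p$ is
\[
e^{\alpha_e/\hbar}\sum_{k\ge0}\frac{e^{k\ell}}{\prod_{j=1}^k j\hbar(w+j\hbar)}
=e^{(\alpha_e+\Theta(w,e^\ell))/\hbar}\cdot(\text{a power series in }\hbar),
\]
and similarly at $q$. In each order in $(Q,s)$ all terms are power series in $w$ and $\hbar$ divided by products of the forms $\hbar$ and $w\pm j\hbar$, so they can be re-expanded at $\hbar=0$. Comparing exponents gives \eqref{eq:normal}, with $\alpha_e$ and $\beta_e$ regular along the wall. Their coefficients are rational by \eqref{eq:normal} and induction on the order.

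Next we choose $\chi$. Take coordinates $\lambda_1,\lambda_2$ such that $\lambda_2=0$ is not a wall. Write the vector $U=(U_p)$ as $\sum g_iH_i$. The $g_i$ have poles only on walls, so their denominators are monic in $\lambda_1$. Division with remainder defines the polynomial part $[U]\in H_T^*(X)[[Q,s]]$. Since $[U(\chi)]=\chi+O(Q)$, there is a unique $\chi$ with
\[
[U(\chi)]=[U(0)]+\sum s_iH_i .
\]
By homogeneity $[U(0)]$ is a constant multiple of $Q$. At $s=0$ we have $\chi=0$, and the homogeneous classes $\partial\chi/\partial s_i=H_i+O(Q)$ form a basis. Together with the divisor equation this gives (1) and (2).

It remains to prove convergence. As in~\cite{Mi}, we use a fixed point equation. Along a wall, $H_T^*(X)$ is isomorphic to the equivariant cohomology of the fixed locus of its subtorus. So by \eqref{eq:normal} the principal parts of the $g_i$ on the wall are those of the vector with entries $\pm\Theta(w,e^\ell)$ at the ends of its edges. Each $g_i$ is the sum of its polynomial part and its principal parts. Therefore
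\[
U=[U]+\Lambda(\Theta),\qquad \beta_e=\bigl(U_p-U_q-2\Theta(w,e^\ell)\bigr)/w,
\]
where $\Lambda$ is a linear operator given by Cauchy integrals in $\lambda_1$.

Fix a small $r_0>0$. Consider the Banach space of tuples $(\beta_e)$ of bounded holomorphic functions on the tubes of radius $2\delta_0|\lambda|$ around the walls, over $r_0<|\lambda_2|<3$. Evaluate $\Theta$ on the outer halves of the tubes and take the holomorphic part of the expression for $\beta_e$. We get an analytic fixed point equation. Its right side does not depend on $\beta$ at $Q=0$, because $e^{\ell_e^0}$ is $Q^{d_e}$ times a bounded function. By the implicit function theorem it has an analytic solution, which equals the formal one. Near $\lambda_2=0$ the coefficients of $U_p$ are holomorphic, and convergence there follows from the maximum principle.
\end{proof}

From now on $Q=e^{-L}$ with $L$ real and large, and $|s|<Q$. We define an $n$-sheeted cover $\Sigma$ of~$\bS$, depending on $s$. Away from the walls its sheets are the fixed points. Near the wall of $e$, the sheets $p$ and $q$ are joined into the critical locus $e^y-e^{\ell-y}=w$ of $F_e$, with coordinate $e^y$. The functions $u_p$ and the critical values of the $F_e$ glue to a function $u$ on $\Sigma$, defined modulo $2\pi iM$. Thus
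\[
\partial_{s_i}u,\qquad \kappa=u-\langle\lambda,\partial_\lambda u\rangle,\qquad S=\exp(\partial_\lambda u)\in M\otimes\CC^*
\]
are single-valued and holomorphic on $\Sigma$. (The components of $S$ are the Seidel elements, compare~\cite{Ir}.)

\begin{proposition}\label{p:cover}
The cover $\Sigma$ and these functions extend over the ball $|\lambda|<2$. The fibre over $\lambda=0$, $s=0$ is $\QS_X$, with its function $\kappa$ multiplied by $Q$. For $s$ outside a proper analytic subset, $\kappa$ takes $n$ distinct values over $\lambda=0$.
\end{proposition}
\begin{proof}
The functions $\partial_{s_i}u$ form a basis of the algebra of functions on $\Sigma$ over $\bS$. Indeed, near a wall they equal $\partial_{s_i}\alpha_e+e^{\ell-y}\partial_{s_i}\beta_e$, and as $Q,s\to0$ their coefficients tend to those of the restrictions of the $H_i$ to the fixed locus. By Hartogs' theorem, the structure constants and the coordinates of $\kappa$ and $S^{\pm1}$ extend to the ball. This defines the extension. Proposition~\ref{p:normal}(2) identifies the central fibre, since $\kappa=Q\partial_Qu$ at $s=0$ by homogeneity. The formulas $u=\kappa+\langle\lambda,\log S\rangle$ and $\partial_\lambda u=\log S$ persist by analytic continuation.

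Choose a branch of $\log S$ near the fibre over $\lambda=0$, and a line $\CC\xi$ that is not a wall. Write $\langle\xi,\log S\rangle=\sum b_i(\lambda,s)\,\partial_{s_i}u$. The vector field $\partial_\xi-\sum b_i\partial_{s_i}$ on $\CC\xi\times\CC^n$ annihilates all $n$ branches of~$u$, and it is transversal to $\lambda=0$. At a general point these branches are distinct, because their differentials in $s$ are linearly independent. Following the flow to $\lambda=0$ proves the last assertion.
\end{proof}

We call such values of $s$ \textbf{regular}. The covering used in Section~\ref{s:prel} consists of the points of $\Sigma$ together with a branch of $\log S$. In Sections~\ref{s:infinity} and~\ref{s:ext} we fix a regular $s$. Continuation to $\lambda=0$ shows that
\begin{equation}\label{eq:nonlinear}
\text{for $a,b$ in different strands, $u(a)-u(b)$ is not a linear form on any line through $0$.}
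\end{equation}

\section{Frames at infinity}\label{s:infinity}

In this section we construct frames over $\bS$. We choose a small $\varepsilon>0$, then $\delta\ll\varepsilon$, and then a large~$L$. The symbols $O$ and $o$ refer to $L\to\infty$, with $\varphi$ in a bounded interval.

\subsection{Away from the walls}

Let $\bS^\circ\subset\bS$ consist of the points at distance more than $Q^{1/3}|\lambda|$ from every wall. The walls cut $\ft_\RR$ into chambers. We call $(\lambda,\varphi)$ \textbf{adapted} to a chamber $\sigma$ if
\[
\Re\bigl(e^{-i\varphi}w(\lambda)\bigr)>\varepsilon|w(\lambda)|\quad\text{for all weights $w$ positive on $\sigma$.}
\]
Let $\lambda\in\bS^\circ$ and let $(\lambda,\varphi)$ be adapted to $\sigma$. We take all $\arg w(\lambda)$ in $(\varphi-\pi/2,\varphi+3\pi/2)$. This identifies $P_\lambda$ with $X^T\times M$, where $u(p,\mu)=u_p+2\pi i\mu(\lambda)$. For an edge with weight $w$ at $p$, we get from Proposition~\ref{p:normal}
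\begin{equation}\label{eq:edge}
\Re\frac{u(q,\mu)-u(p,\mu)}{w(\lambda)}=d_eL+2\log|w(\lambda)|+O(1)\ge L/4 .
\end{equation}

Let $X_p$ be the Bia\l ynicki-Birula cell at $p$ whose tangent weights are positive on $\sigma$. Filter $\cC$ by supports in closed unions of cells. The sheaves $\cO_{X_p}(\mu)$ form a basis of the quotient that corresponds to~$p$. By Lemma~\ref{l:lift} they lift to a basis $(E_a)$ of $\cC$.

Put $\eta_q^-=2\pi\sum|w(\xi)|$, the sum over the weights $w\in W_q$ negative on $\sigma$. Restrict to an open union of cells in which $X_q$ is closed. By adjunction and Nakayama's lemma, as in~\cite{HL}, the two orthogonality conditions for $a=(p,\mu)$ become
\begin{equation}\label{eq:window}
h(a)\le h(q,\nu)<h(a)+\eta^-_q\quad\text{for all $q\ne p$ and all weights $\nu$ of the derived fibre $E_a|_q$.}
\end{equation}
Together with the fibre at $p$ this characterizes $E_a$. So the basis does not depend on the order in which the cells are attached.

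\begin{lemma}\label{l:order}
Let $a=(p,\mu)$ and $b=(q,\nu)$ with $q\ne p$. If $h(a)=h(b)$ and $\Hom(E_a,E_b)\ne0$, then $\Re z(a)<\Re z(b)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:lift} and \eqref{eq:window}, $\nu$ is a weight of $E_a|_q$. We first show that every weight $\nu$ of $E_a$ at any $q\ne p$ has a predecessor. By this we mean an edge from some $p'$ to $q$, whose weight $w$ at $p'$ is positive on $\sigma$, and a weight $\nu'$ of $E_a|_{p'}$ such that
\begin{equation}\label{eq:pred}
\Re z(q,\nu)-\Re z(p',\nu')\ge|w(\lambda)|L/4-O(1).
\end{equation}

Let $N$ be the opposite cell at $q$. It is a vector space with coordinates $x_j$ whose weights $w_j$ are positive on $\sigma$, and its axes are edges that lead to points $p_j$. By \eqref{eq:window}, the weights of $R\Gamma(N,E_a)$ have height at least $h(a)$, and those of the local cohomology at $q$ have smaller height. So every weight of $R\Gamma(N,E_a)$ occurs in $R\Gamma(N\setminus q,E_a)$. The Koszul complex then shows that $\nu$ is at bounded distance from a weight $\nu''$ of $R\Gamma(N\setminus q,E_a)$.

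Number the $w_j$ in angular order, so that $\arg w_j(\lambda)$ does not increase. Stratify $N\setminus q$ by the sets $\{x_1=\dots=x_{j-1}=0,\ x_j\ne0\}$. A subtorus contracts the $j$-th stratum onto the $j$-th axis. Computing local cohomology along the strata, we find $j$ and a weight $\nu'$ of $E_a|_{p_j}$ with
\[
\nu''=\nu'+\sum n_kw_k,\qquad n_k\le0\text{ for }k<j,\qquad n_k\ge0\text{ for }k>j.
\]
Each term $\Re(2\pi i\,n_kw_k(\lambda)/w_j(\lambda))$ is non-negative. So by \eqref{eq:edge} the difference $D=z(q,\nu'')-z(p_j,\nu')$ satisfies $\Re\bigl(D/(e^{-i\varphi}w_j(\lambda))\bigr)\ge L/4$. Moreover $\Im D=O(1)$ by \eqref{eq:window}. As the parameter is adapted, \eqref{eq:pred} follows.

Following predecessors, we reach $p$ in at most $n$ steps, and all weights of $E_a|_p$ are at bounded distance from $\mu$. If one of the edges used has $|w(\lambda)|\ge\delta$, the sum of the inequalities \eqref{eq:pred} proves the lemma.

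Otherwise there is only one edge, since the weights of adjacent edges are independent. In this case $\xi$ is close to its wall, and we can attach $X_p$ and $X_q$ consecutively. On an open set in which $X_p\cup X_q$ is closed, $E_a$ is then the pullback of a line bundle on the edge, extended by zero. Hence $\nu\in\mu+\ZZ w$. By \eqref{eq:edge} the real number $z(b)-z(a)$ is positive.
\end{proof}

\subsection{Near a wall}

Let $\xi_0$ be a primitive integral vector on a wall, and let $w$ denote a weight that vanishes on it. Write $\lambda=v\xi_0+\lambda'$ with $\lambda'\perp\xi_0$. We consider the parameters with
\begin{equation}\label{eq:tube}
|\lambda'|<2Q^{1/3}|\lambda|,\qquad|\varphi-\arg v|<1,\qquad|\Re(e^{-i\varphi}w(\lambda))|>\varepsilon|w(\lambda)| .
\end{equation}

For an edge $e$ on this wall we use the standard mirror description of $\PP^1$. A point $a\in P_\lambda$ over $e$ is a pair $(y,\mu)$ with $F_e'(y)=0$, modulo $(y-2\pi i,\mu)\sim(y,\mu+w)$. We choose the representative with $|\Im y-\varphi|\le\pi$ and write $\mu=\mu_a$. The function $e^{-i\varphi}F_e$ tends to $+\infty$ in the valleys
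\[
V_k^+\colon\ \Re y\to+\infty,\ \Im y=\varphi-2\pi k,\qquad
V_k^-\colon\ \Re y\to-\infty,\ \Im(\ell-y)=\varphi+2\pi k .
\]
To an arc from $V_k^+$ to $V^-_{k'}$ we attach the line bundle on $e$ with weights $kw$ at $p$ and $k'w$ at $q$. To an arc from $V_k^+$ to $V_{k'}^+$ we attach the cyclic torsion sheaf at $p$ whose derived fibre has weights $kw$ and $k'w$, and similarly at $q$. Disjoint arcs give orthogonal objects unless they end in a common valley. In that case there is exactly one morphism, from the arc on which $\Im(e^{-i\varphi}F_e)$ is smaller, and its cone corresponds to the concatenation of the arcs.

Let $G_a$ be the object attached to the thimble through $y$, twisted by $\mu$. Here the thimble is the arc on which $e^{-i\varphi}(F_e-F_e(y))\ge0$. Thimbles of different heights are disjoint, and when heights cross they change by concatenation. Hence the $G_a$ obey the mutation rule, with blocks of at most two elements. They are single-valued by construction.

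Suppose $\lambda\in\bS^\circ$ and $\Re(e^{-i\varphi}w(\lambda))>0$. Then the thimble of $(q,0)$ joins $V_0^-$ to $V_1^-$, and that of $(p,0)$ joins $V_0^+$ to a valley on the other side. So the $G_a$ are the lifts of the bases of the two cells of~$e$. The other sign is symmetric. By transport, the $G_a$ form a basis of $\mathrm D^b_T(e)$ throughout \eqref{eq:tube}.

The weights of $G_a$ are at distance $O(L)$ from $\mu_a$. Indeed, the part of a thimble where both exponentials are $O(|w|)$ has horizontal extent $O(L)$. Since $\Im(e^{-i\varphi}F_e)$ is constant on it, the last condition in \eqref{eq:tube} bounds its vertical extent by $O(L)$. On the remaining part $\Im y$ changes by $O(1)$.

For an isolated fixed point of $\xi_0$ let $G_a$ be the character $\mu_a$. The \textbf{row} of $a$ is the pair formed by its fixed component $Z$ and the integer $\mu_a(\xi_0)$. Let $A_Z$ be the value at $v\xi_0$ of $A_p+\alpha_e$, or of $u_p$ if $Z=p$. Put $z_0(a)=e^{-i\varphi}(A_Z+2\pi iv\mu_a(\xi_0))$ and $h_0=\Im z_0$; these depend only on the row. Since $\lambda'=O(Q^{1/3})$,
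\begin{equation}\label{eq:rows}
z(b)-z(a)=z_0(b)-z_0(a)+O\bigl(Q^{1/3}(L+|\mu_b-\mu_a|)\bigr).
\end{equation}

Stratify $X$ by the attracting sets of $\xi_0$, grouping the components $Z$ by the integer $\eta_Z(\xi_0)$. The pullbacks of the $G_a$ to a stratum form a basis of the corresponding quotient of $\cC$. Indeed, a morphism between them that does not come from $Z$ raises $\mu(\xi_0)$ by some $r\ge1$ and has $|\mu_b-\mu_a|=O(L+r)$, so it raises the height by \eqref{eq:rows}. Lemma~\ref{l:lift} now gives frames. By uniqueness, over $\bS^\circ$ they are the frames constructed before.

Fix a small constant $\gamma>0$. We call $(v,\varphi)$ \textbf{separated} if two conditions hold. First, rows with different $\eta_Z(\xi_0)$ have values of $h_0$ more than $\gamma$ apart. Second, at $\lambda'=0$ the two critical values of each $F_e$ have different heights.

The quotient of $h_0$ by its period is $-L\eta_Z(\xi_0)\tan(\arg v-\varphi)/2\pi$ plus a function with bounded derivative in $\varphi$. So for each $v$ there are separated $\varphi$ in every subinterval of length $1/10$. The pairs with $\varphi=\arg v=1$ are also separated. There $h_0/|v|\in-\eta_Z(\xi_0)+\pi\ZZ+o(1)$, and $\arg(e^{\ell/2-i\varphi})\in-d_e/2+\frac{\pi}{2}\ZZ+o(1)$.

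\begin{lemma}\label{l:wall}
These frames are flat near the parameters \eqref{eq:tube} for which $e^{-i\varphi}\lambda$ is an irrational vector of $\ft_\RR$, and near those for which $(v,\varphi)$ is separated. In the second case they extend to a flat family in a neighbourhood of $\lambda'=0$.
\end{lemma}
\begin{proof}
In the first case $\Re z=-L|v|\eta_Z(\xi_0)+O(1)$ on every strand, so deeper strata lie further to the right. Hence Lemma~\ref{l:glue} applies.

In the second case we use the main theorem of~\cite{HL} for $\xi_0$. It gives a semiorthogonal decomposition of $\cC$ into rows, ordered by $h_0$. Each row is the image of a weight summand of $\mathrm D^b_T(Z)$ under a fully faithful functor $\Phi$, defined by a window of $\xi_0$-weights at each of the other components.

After a twist by a power of $\omega_X$ of size $O(L)$ and by a character, these windows have bounded positions. So finitely many functors $\Phi$ occur up to such twists, and they commute with twisting by~$w$. It follows that $\Hom(\Phi G_a,\Phi G_b)\ne0$ implies $|\mu_b-\mu_a|=O(L)$.

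Two rows of one stratum at distance less than $\gamma$ have the same windows on the other strata, so they are orthogonal. Therefore a nonzero morphism between different rows raises $h_0$ by at least $\gamma$, and by \eqref{eq:rows} it raises $h$. Thus $\Phi G_a$ is the lifted frame, and the blocks of the $G_a$ give a single-valued local model. At $\lambda'=0$ the thimbles give the twists of two consecutive line bundles, with different heights, and this persists nearby.
\end{proof}

By Proposition~\ref{p:normal}(1), the substitution
\begin{equation}\label{eq:symmetry}
(\lambda,s_j,\varphi)\mapsto\bigl(e^{2\pi i/m}\lambda,\ e^{2\pi i(1-\deg H_j)/m}s_j,\ \varphi+2\pi/m\bigr)
\end{equation}
preserves the configuration $z$. It changes the label $(p,\mu)$ to $(p,\mu+\eta_p/m)$, because $\log w$ increases by $2\pi i/m$. The labels of the valleys change accordingly. Hence \emph{the substitution \eqref{eq:symmetry} twists all our frames by $\cO(1)$}. In particular, adding $2\pi$ to $\varphi$ twists them by $\omega_X^{-1}$ and does not change their stabilizers.

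\subsection{Gluing}

\begin{proposition}\label{p:boundary}
For every irrational unit vector $\xi\in\ft_\RR$ the frames are flat near the set of parameters $(re^{i\varphi}\xi,\varphi)$ with $1/2<r<2$. On the non-real part of $\bS$ there is a flat family $\Gamma$ that agrees near these sets with the stabilizers of the frames.
\end{proposition}
\begin{proof}
The first assertion follows from Lemmas~\ref{l:glue}, \ref{l:order} and~\ref{l:wall}.

For the second, we work over one of the two half-planes of $\PP(\ft)\setminus\PP(\ft_\RR)$. Let $V_\sigma\subset\bS^\circ$ be the set of $\lambda$ that have an angle $\varphi$ adapted to $\sigma$. These angles form an interval modulo $2\pi$. By Lemmas~\ref{l:glue} and~\ref{l:order} the frames are flat near $(\lambda,\varphi)$, unless $\mu(\xi)=0$ for some $\mu\ne0$ and $h(a)=h(b)$ for some $a,b$ in different strands. In that event $(u(a)-u(b))/i\mu(\lambda)$ is real. By \eqref{eq:nonlinear} this confines $\lambda$ to countably many real hypersurfaces. So for general $\lambda$ the stabilizer does not depend on $\varphi$. Every $\lambda\in V_\sigma$ has an adapted $\varphi$ with irrational $\xi$, so we obtain a flat family $\Gamma_\sigma$ on $V_\sigma$.

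Let $w_1,w_2$ be the positive weights that bound $\sigma$. An adapted angle exists if and only if the angle between $w_1(\lambda)$ and $w_2(\lambda)$ is less than $\pi-2\arcsin\varepsilon$. In the hyperbolic metric this condition defines a neighbourhood of fixed radius of a half-plane, and the tubes around the walls cut out half-planes. Thus the images of the $V_\sigma$ are convex, and the intersections of the $V_\sigma$ are connected. For small $\varepsilon$ the $V_\sigma$ cover our half of $\bS^\circ$ and have a common point.

Let $\sigma,\sigma'$ be the chambers adjacent to $\xi_0$. For fixed $v$ the vector $\lambda'$ runs over a half-disc. Choose two separated angles that differ by at least $1/2$. By Lemma~\ref{l:wall}, each gives a flat family of stabilizers near $\lambda'=0$ and outside a narrow sector. The two domains cover the half-disc and have connected intersection. Both families agree with $\Gamma_\sigma$ near the corner of the half-disc on the side of $\sigma$. So they glue to a flat family on the half-disc. On the outer half-annulus it agrees with $\Gamma_\sigma$, and for the same reason with $\Gamma_{\sigma'}$.

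It follows that all $\Gamma_\sigma$ agree at the common point, hence on all intersections, and that they extend over the tubes. Finally, suppose that $\xi$ lies in a tube. The frames near its line have stabilizer $\Gamma$ at $\varphi=\arg v=1$, and hence everywhere by flatness.
\end{proof}

\section{Extension of frames}\label{s:ext}

The goal of this section is the following theorem.

\begin{theorem}\label{t:extend}
For every irrational unit vector $\xi\in\ft_\RR$, the frames extend to a flat family near the set of all parameters $(re^{i\varphi}\xi,\varphi)$ with $0<r\le1$.
\end{theorem}

For a line $\tau\in\PP(\ft)$ that is not rational, let $\rho(\tau)\le1/2$ be the infimum of the numbers $\rho>0$ with the following property.
\begin{itemize}
\item If $\tau$ is not real: $\Gamma$ extends to a flat family near $\{\lambda\in\tau:\rho\le|\lambda|\le1\}$.
\item If $\tau$ is real: for both unit vectors $\xi\in\tau\cap\ft_\RR$, the frames extend to a flat family near $\{(re^{i\varphi}\xi,\varphi):\rho\le r\le1\}$.
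\end{itemize}
These sets are compact modulo the periodicity in $\varphi$. So by Corollary~\ref{c:stab} and Proposition~\ref{p:boundary} the function $\rho$ is upper semicontinuous. We show that it behaves like a Hartogs radius. In suitable orthonormal coordinates we write $\lambda=\zeta\cdot(1,\tau)$.

We will use the Zariski--van Kampen theorem in the following form. If a curve in a bidisc is finite over the first factor, then the fundamental group of its complement is generated by the loops in a general fibre.

\begin{lemma}\label{l:subharmonic}
Suppose $\tau_0$ is not rational and $\rho(\tau_0)>0$. Then there is a subharmonic function $\psi$ near $\tau_0$ such that
\[
\psi(\tau)+\tfrac12\log(1+|\tau|^2)\le\log\rho(\tau)
\]
for almost all $\tau$, with equality at $\tau_0$.
\end{lemma}
\begin{proof}
Let $\lambda_0\in\tau_0$ with $|\lambda_0|=\rho(\tau_0)$. We first describe the extension problem near $\lambda_0$ by a covering space.

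Suppose $\tau_0$ is real. Approach $\lambda_0$ from outside along a general segment in $\tau_0$. On this line $\Re z$ is constant on each strand, and by \eqref{eq:nonlinear} its values are eventually distinct and keep their order. Filter $\cC$ by the spans of the $k$ rightmost strands. By the mutation rule, this filtration and the bases of its quotients are constant along the segment. Lift these bases with the limiting heights at $\lambda_0$, using Lemma~\ref{l:lift}. The level sets of $h$ are finite since $\xi$ is irrational, and we take them as clusters. By uniqueness of lifts, the frames on the segment near $\lambda_0$ are obtained by mutations inside the clusters. We get a local model at $\lambda_0$. Its branches form a covering of $U\setminus\Delta$, where $U$ is a neighbourhood of $\lambda_0$ and $\Delta$ is the curve of collisions inside clusters.

Suppose $\tau_0$ is not real. Let $\Delta\subset U$ be the curve of all collisions, and surround the points of $u(P_{\lambda_0})$ by small discs. The loops in $U\setminus\Delta$ whose braids in all these discs belong to $\Gamma$ form a subgroup. It defines a covering of $U\setminus\Delta$.

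In both cases the covering is connected, and the given family is a section near the outer part of~$\tau_0\cap U$. If the covering were trivial for every $\lambda_0$, the family would extend past the circle $|\lambda|=\rho(\tau_0)$. So we may fix $\lambda_0$ for which it is non-trivial on every neighbourhood. By \eqref{eq:nonlinear} the line $\tau_0$ is not contained in $\Delta$. We can therefore take $U$ to be the product of a disc in $\tau$ and a polar rectangle in~$\zeta$, with $\Delta$ finite over the disc.

Let $r(\tau)$ be the infimum of the radii $r$ in this rectangle such that the section extends near the part $|\zeta|\ge r$ of the fibre over $\tau$. Put $\psi=\log r$. This function is upper semicontinuous, and we have equality at $\tau_0$. By the Zariski--van Kampen theorem the section does not extend over the whole of a general fibre. On a non-real line it does extend as far as $\Gamma$ is flat, by Corollary~\ref{c:stab} and the construction. This gives the inequality for almost all $\tau$.

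Suppose that $\psi$ is not subharmonic. Then there are a point $\tau_1$, a constant $c>0$, and a holomorphic function $k$ with $k(\tau_1)=0$, such that near $\tau_1$
\[
\psi(\tau)\le\psi(\tau_1)+\Re k(\tau)-c|\tau-\tau_1|^2 .
\]
In particular $r(\tau_1)$ is not the inner radius of the rectangle. Take any $\zeta_1$ with $|\zeta_1|=r(\tau_1)$, and consider the curves $\zeta=\zeta_1e^{k(\tau)+\vartheta}$ for small $\vartheta\in\CC$. Adding a cubic term to $k$ and decreasing $c$, we may assume that the curve $\vartheta=0$ is not contained in $\Delta$. For real $\vartheta>0$ the curves lie in the region where the section is defined. By the Zariski--van Kampen theorem for the projection to $\vartheta$, the section extends near $(\tau_1,\zeta_1)$. As $\zeta_1$ was arbitrary, this contradicts the definition of $r(\tau_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{t:extend}}]
Suppose $\rho(\CC\xi)>0$. Let $\tau_1,\tau_2,\dots$ be the rational lines, and let $d\le1$ be the chordal distance on $\PP(\ft)$. Choose $c_j>0$ with $\sum c_j<1$, decreasing so fast that
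\[
\Psi(\tau)=\log\rho(\tau)+\sum_jc_j\log d(\tau,\tau_j)
\]
is finite at $\CC\xi$. Put $\Psi=-\infty$ at the rational lines. Then $\Psi$ is upper semicontinuous on $\PP(\ft)$, so it attains its maximum at some $\tau_0$. This line is not rational, and $\rho(\tau_0)>0$.

By Lemma~\ref{l:subharmonic}, almost everywhere near $\tau_0$ the function $\Psi$ is bounded below by the sum of a subharmonic function and $\frac12(1-\sum c_j)\log(1+|\tau|^2)$, with equality at $\tau_0$. The last term is strictly subharmonic. So the mean of $\Psi$ over a small disc around $\tau_0$ exceeds $\Psi(\tau_0)$, a contradiction.
\end{proof}

\section{The rectangular part and the residual category}\label{s:proof}

\subsection{Exceptional collections on $X$}

Fix an irrational unit vector $\xi$. For a regular $s$ let $\kappa_1(s),\dots,\kappa_n(s)$ be the values of $\kappa$ over $\lambda=0$. They are local coordinates on the set of regular $s$, since the $\partial_{s_i}u$ form a basis.

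Suppose the numbers $\Re(e^{-i\varphi}\kappa_j(s))$ are distinct. Let $\cF_k(s,\varphi)\subset\cC$ be generated by the $k$ rightmost strands of the frame at $(re^{i\varphi}\xi,\varphi)$. By the mutation rule it does not depend on $r$ for small $r$, and it is locally constant in $\varphi$. It is also locally constant in $s$. Indeed, a path from $r=1$ that avoids collisions is covered by finitely many local models, and these persist for nearby $s$.

\begin{proposition}\label{p:linear}
There is a full exceptional collection $E_1(s,\varphi),\dots,E_n(s,\varphi)$ in $\Db(X)$ such that the twists of its first $k$ objects generate $\cF_k(s,\varphi)$. As a collection over the configuration $e^{-i(\varphi+\pi/2)}\kappa_j(s)$, it is compatible with transport along all paths $(s,\varphi)$ with $s$ regular.
\end{proposition}
\begin{proof}
We may take $s$ general, so that as $\varphi$ increases the strands pass each other one pair at a time. Suppose strand $j$ overtakes strand $i$, and $\cF_k$ changes to $\cF_k'$. The configuration turns clockwise, so at this moment $\Im(e^{-i\varphi}\kappa_j)>\Im(e^{-i\varphi}\kappa_i)$. We claim that
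\begin{equation}\label{eq:swap}
\Hom(\cF_k',\cF_k)=0\quad\text{in }\cF_{k+1}/\cF_{k-1}.
\end{equation}

Let $\lambda=\zeta\xi$ tend to $0$ along the curve on which the two strands have the same real part. Their objects in the quotient can change only at collisions between them. These are the solutions of $(u_i-u_j)/\zeta=2\pi i\mu(\xi)$, and they are simple for small $\zeta$. The monodromy around such a solution is the full twist of two points. It is trivial by Theorem~\ref{t:extend}, so the two objects are orthogonal by Lemma~\ref{l:transport}(3). Thus the basis of the quotient is constant along the curve. The periods tend to zero, so any given point of strand $j$ is eventually higher than any given point of strand $i$. This proves \eqref{eq:swap}.

Now increase $\varphi$ by $\pi$, starting from $\varphi_0$. Each pair of strands is exchanged once. Put $\cE_1=\cF_1(\varphi_0)$, and let $\cF$ be the span of the strands that have overtaken the first one. By \eqref{eq:swap} and induction on the exchanges, $\Hom(\cF,\cE_1)=0$, and $\cF$ and $\cE_1$ generate the next step of the filtration. At the end we get $\cC=\langle\cE_1,\cF\rangle$.

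The images of the filtrations in $\cC/\cE_1$ again satisfy \eqref{eq:swap}. For an exchange to the left of the first strand the subquotient is the same. For an exchange to its right we use that $\cF$ embeds into $\cC/\cE_1$. By induction on $n$ we obtain
\[
\cC=\langle\cE_1,\dots,\cE_n\rangle,\qquad\cF_k(\varphi_0)=\langle\cE_1,\dots,\cE_k\rangle,
\]
where $\cE_k$ has a basis that consists of the twists of one object $E_k$.

Equivariant objects generate $\Db(X)$, so the $E_k$ generate the components of a semiorthogonal decomposition of $\Db(X)$. Hence the $M$-graded dg algebra $R=R\mathrm{Hom}_X(E_k,E_k)$ is smooth and proper~\cite{LS}. Grade it by $\xi$. Its cohomology is $\CC$ in weight $0$, and all other weights are positive. By smoothness the module $\CC$ has a finite minimal semifree resolution. The top weight of its generators plus the top weight of $R$ occurs in the cohomology of this resolution. So both are zero, and $E_k$ is exceptional on $X$.

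Finally, \eqref{eq:swap} says that an exchange replaces $(E_k,E_{k+1})$ by $(E_{k+1},\mathbb R_{E_{k+1}}E_k)$, where $\mathbb R$ is the right mutation. This is the rule of transport for the rotated configuration.
\end{proof}

\subsection{Decomposition along the quantum spectrum}

\begin{theorem}\label{t:spectrum}
For general $\theta\in\RR$ there is a semiorthogonal decomposition of $\Db(X)$ with components $\cA_x(\theta)$, indexed by the points $x\in\QS_X$ and ordered by $\Im(e^{-i\theta}\kappa(x))$, such that:
\begin{enumerate}
\item $\cA_x(\theta)$ has a full exceptional collection whose length is the length of $\QS_X$ at $x$;
\item components with the same value of $\kappa$ are completely orthogonal;
\item the decomposition varies with $\theta$ by transport;
\item $\cA_{gx}(\theta+2\pi/m)=\cA_x(\theta)\otimes\cO(1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\theta=\varphi+\pi/2$. For small regular $s$ the points $\kappa_j(s)$ lie in small discs around the values of $\kappa$ on $\QS_X$. By Proposition~\ref{p:linear}, the subcategory generated by the objects in one disc does not depend on $s$.

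The points also fall into groups indexed by $x\in\QS_X$. The size of a group is the length of $\QS_X$ at~$x$, since $\Sigma$ is flat. For a general vector $s^1$, the function $\sum s_i^1\partial_{s_i}u$ takes distinct values $b_x$ at the points~$x$, and $s=ts^1$ is regular for small $t\ne0$. The group of $x$ then lies at $\kappa(x)+tb_x+o(t)$. For general $\arg t$ it generates a semiorthogonal component $\cA_x(\theta)$.

When $t$ goes once around $0$, the groups in one disc perform a full twist. The collection of Proposition~\ref{p:linear} is single-valued, so Lemma~\ref{l:transport}(3) gives (2). Consequently the components do not change when the groups move around each other, and so they do not depend on $s^1$ and $t$. Parts (1) and (3) are now clear.

The symmetry \eqref{eq:symmetry} twists the frames by $\cO(1)$ at $r=1$, and hence for all $r$ by flatness. On the central fibre it acts as $g$. This proves (4).
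\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Fix a general $\theta_0$. Put $\cR_x=\cA_x(\theta_0)$ for $\kappa(x)=0$, and let $\cR$ be their sum.

For $\theta\in\RR$ let $\cB(\theta)$ be generated by the $\cA_x(\theta')$ with $\kappa(x)\in\RR_{>0}e^{i\theta}$, where $\theta'$ is close to $\theta$. These are the rightmost points of their height in $e^{-i\theta}\kappa$, so $\cB(\theta)$ does not depend on the side from which $\theta'$ approaches $\theta$. Let $\theta_1<\dots<\theta_N$ be the arguments in $(\theta_0,\theta_0+2\pi)$ of the nonzero values of $\kappa$. We claim that
\begin{equation}\label{eq:rays}
\Db(X)=\langle\cR,\cB(\theta_1),\dots,\cB(\theta_N)\rangle .
\end{equation}

Start from the configuration $e^{-i\theta_0}\kappa$. Slide the nonzero points along their rays until they are close to a common circle. Then divide all their arguments, taken in $(0,2\pi)$, by a factor that grows from $1$ to $4$. No point crosses the positive real axis. By Lemma~\ref{l:transport}(1), transport gives a decomposition that starts with $\cR$ and has one further component for each ray.

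To identify the $j$-th component, start from $e^{-i\theta_j}\kappa$ instead. The motion to the same final configuration is homotopic to the following one: slide the points to the circle, contract the arguments towards the $j$-th ray, and rotate by $(\theta_j-\theta_0)/4<\pi/2$. During this motion the horizontal rays of the $j$-th group point out of the circle, so no other point crosses them. Hence the $j$-th component is $\cB(\theta_j)$, which proves \eqref{eq:rays}.

Let $\cA$ be generated by the $\cB(\theta_j)$ with $\theta_j<\theta_0+2\pi/m$. By Theorem~\ref{t:spectrum}(4) we have $\cB(\theta+2\pi/m)=\cB(\theta)\otimes\cO(1)$, so \eqref{eq:rays} takes the form \eqref{eq:main}. Properties (1) and (2) follow from Theorem~\ref{t:spectrum}(1) and~(2).

As $\theta$ increases from $\theta_0$ to $\theta_0+2\pi/m$, the components over $\kappa=0$ are mutated to the right through the categories $\cB(\theta_j)$ that generate $\cA$. Therefore
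\[
\cR_x\otimes\cO(1)=\cA_{gx}(\theta_0+2\pi/m)=\mathbb R_{\cA}(\cR_{gx}),
\]
and applying $\mathbb L_\cA$ gives property (3).
\end{proof}

\section{Applications}\label{s:app}

We finish with examples and two direct consequences.

\subsection{Examples}

\begin{corollary}
Theorems~\textup{\ref{thm:main}} and~\textup{\ref{t:spectrum}} apply to the following smooth Fano varieties:
\begin{enumerate}
\item subvarieties of a flag variety $G/P$ that are stable under a maximal torus of $G$;
\item horospherical varieties, in particular all those of Picard rank one;
\item $G\times G$-equivariant compactifications of a connected reductive group $G$, in particular the wonderful compactifications of all adjoint groups.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) the tangent weights at a fixed point are pairwise non-proportional roots.

For the other cases, let $X'\to X$ be an equivariant surjection of projective varieties. By the Borel fixed point theorem, every fixed point and every invariant curve of $X$ is the image of one in $X'$. So it suffices to find a GKM variety $X'$. In (2) we take a smooth toroidal model, which is a toric bundle over a flag variety. We act by a maximal torus of $G$ together with the torus of the fibre. The horizontal weights are distinct roots and vanish on the second torus, and the vertical weights restrict to a basis of its characters. In (3) we take a regular compactification, which is GKM by~\cite{Br}.
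\end{proof}

\subsection{Reduced spectrum}

\begin{corollary}
If $X$ is a Fano GKM variety and $\QS_X$ is reduced, then the residual category in \eqref{eq:main} is generated by completely orthogonal exceptional objects.
\end{corollary}
\begin{proof}
Each $\cR_x$ is generated by one exceptional object.
\end{proof}

\subsection{Fractional Calabi--Yau categories}

\begin{corollary}
Let $X$ be a Fano GKM variety of index $m$ on which quantum multiplication by $c_1(X)$ is invertible. Let $Y\in|\cO(d)|$ be a smooth divisor with $0<d<m$, and put $c=\gcd(d,m)$. Then
\[
\Db(Y)=\langle\cA_Y,\cA|_Y,\dots,\cA|_Y(m-d-1)\rangle,
\]
and the Serre functor of $\cA_Y$ satisfies $\mathbf S^{d/c}\cong[((\dim X+1)d-2m)/c]$.
\end{corollary}
\begin{proof}
Here $\cR=0$, so \eqref{eq:main} is a rectangular Lefschetz decomposition. The assertion is Kuznetsov's theorem on divisors in a variety with such a decomposition~\cite[Corollary~3.7]{Ku}.
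\end{proof}

\begin{thebibliography}{GPPS}
\bibitem[BFK]{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).
\bibitem[BKS]{BKS} P.~Belmans, A.~Kuznetsov, M.~Smirnov, \emph{Derived categories of the Cayley plane and the coadjoint Grassmannian of type F}, arXiv:2005.01989.
\bibitem[Bo]{Bo} A.~Bondal, \emph{Representations of associative algebras and coherent sheaves}, Math. USSR-Izv. 34 (1990); A.~Bondal, M.~Kapranov, \emph{Representable functors, Serre functors, and mutations}, ibid. 35 (1990).
\bibitem[Br]{Br} M.~Brion, \emph{The behaviour at infinity of the Bruhat decomposition}, Comment. Math. Helv. 73 (1998).
\bibitem[Ca]{Ca} W.~Cattani, \emph{On the derived category of $\mathrm{IGr}(3,9)$}, arXiv:2305.06867.
\bibitem[CG]{CG} T.~Coates, A.~Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
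\bibitem[Du]{Du} B.~Dubrovin, \emph{Geometry and analytic theory of Frobenius manifolds}, Proc. ICM Berlin, 1998.
\bibitem[FL]{FL} H.~Fan, Y.-P.~Lee, \emph{On Gromov--Witten theory of projective bundles}, arXiv:1607.00740.
\bibitem[Fo]{Fo} A.~Fonarev, \emph{Minimal Lefschetz decompositions of the derived categories for Grassmannians}, Izv. Math. 77 (2013).
\bibitem[Gi1]{Gi1} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, arXiv:alg-geom/9603021.
\bibitem[Gi2]{Gi2} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic hamiltonians}, arXiv:math/0108100.
\bibitem[GPPS]{GPPS} R.~Gonzales, C.~Pech, N.~Perrin, A.~Samokhin, \emph{Geometry of horospherical varieties of Picard rank one}, arXiv:1803.05063.
\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Ir]{Ir} H.~Iritani, \emph{Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.
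\bibitem[Ka]{Ka} Y.~Kawamata, \emph{Derived categories of toric varieties}, Michigan Math. J. 54 (2006).
\bibitem[Ku]{Ku} A.~Kuznetsov, \emph{Calabi--Yau and fractional Calabi--Yau categories}, J. Reine Angew. Math. 753 (2019).
\bibitem[KS1]{KS1} A.~Kuznetsov, M.~Smirnov, \emph{On residual categories for Grassmannians}, Proc. Lond. Math. Soc. 120 (2020).
\bibitem[KS2]{KS2} A.~Kuznetsov, M.~Smirnov, \emph{Residual categories for (co)adjoint Grassmannians in classical types}, arXiv:2001.04148.
\bibitem[LS]{LS} V.~Lunts, O.~Schn\"urer, \emph{Smoothness of equivariant derived categories}, Proc. Lond. Math. Soc. 108 (2014).
\bibitem[Mi]{Mi} T.~Milanov, \emph{Convergence of the big J-function of a GKM manifold}, arXiv:2611.23650.
\bibitem[SvdK]{SvdK} A.~Samokhin, W.~van der Kallen, \emph{Highest weight category structures on $\mathrm{Rep}(B)$ and full exceptional collections on generalized flag varieties over $\ZZ$}, preprint, 2024.
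\bibitem[Sm]{Sm} M.~Smirnov, \emph{On the derived category of the adjoint Grassmannian of type F}, arXiv:2107.07814.
\bibitem[Wu]{Wu} B.~J.~Wuebben, \emph{Fan symmetries and exceptional collections on toric Fano varieties}, arXiv:2612.13018.
\end{thebibliography}
\end{document}
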